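# Rigidity of stable and minimizing Ginzburg–Landau vortices in dimensions three to six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every stable entire solution $u:\mathbb R^3\to\mathbb R^3$ of the Ginzburg–Landau system that has a zero is the equivariant vortex, up to isometries. Nothing is assumed about energy growth, degree or behaviour at infinity. We deduce the Millot–Pisante classification of local minimizers without its energy bound. In dimensions $N=4,5,6$ we prove that every nonconstant stable solution $u:\mathbb R^N\to\mathbb R^N$ is the vortex. For this we classify the regular stable tangent maps $\mathbb R^5\to\mathbb S^4$ and $\mathbb R^6\to\mathbb S^5$.

## 1. Introduction

We study smooth solutions $u:\mathbb R^N\to\mathbb R^N$, $N\ge3$, of
$$-\Delta u=(1-|u|^2)u. \tag{1}$$
They are the critical points of
$$\mathcal E(u,\Omega)=\int_\Omega \tfrac12|\nabla u|^2+\tfrac14(1-|u|^2)^2 .$$
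Every entire solution satisfies $|u|\le1$ [F], so all its derivatives are bounded.

A solution is a *local minimizer* if it minimizes $\mathcal E$ on every bounded open set for its own boundary values. It is *stable* if
$$Q(\phi)=\int\phi\cdot L\phi\ge0\quad\text{for all }\phi\in C_c^\infty,\qquad L=-\Delta-(1-|u|^2)+2u\otimes u .$$
Local minimizers are stable.

The equivariant solution is $U(x)=f(r)x/r$, where $r=|x|$ and
$$f''+\tfrac{N-1}{r}f'-\tfrac{N-1}{r^2}f+(1-f^2)f=0,\qquad f(0)=0,\quad f(\infty)=1 .$$
We use the following standard facts (see [MP, P, IN]). The profile satisfies $0<f<1$ and $f'>0$. The function $f/r$ is smooth, even and positive. At infinity, $1-f=O(r^{-2})$ and $rf'\to0$.

A *vortex* is a map $TU(x-x_0)$ with $T\in O(N)$ and $x_0\in\mathbb R^N$.

### Previous results

For $N=3$, Millot and Pisante [MP] proved that the following are equivalent:

1. $u$ is a nonconstant local minimizer with $\sup_R R^{-1}\mathcal E(u,B_R)<\infty$;
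2. $\mathcal E(u,B_R)=4\pi R+o(R)$;
3. $|u|=1+O(|x|^{-2})$ and $\deg_\infty u=\pm1$;
4. $u$ is a vortex.

They conjectured that the growth bound in the first condition follows from minimality.

For $N\ge4$, Pisante [P] proved that vortices are local minimizers. He also characterized them among solutions of degree $\pm1$ that have the same leading energy asymptotics as $U$. Ignat and Nguyen [IN] recently settled the minimality of the radial solution in a ball in all dimensions.

In the plane, local minimizers were classified by Mironescu [M] and Sandier [S]. Very recently, Liu and Zhao [LZ] classified the stable planar solutions with $|u|\to1$.

### New results

**Theorem A.** *For a solution $u:\mathbb R^3\to\mathbb R^3$ of (1), the following are equivalent:*

* *(a) $u$ is a nonconstant local minimizer;*
* *(b) $u$ is stable and $\inf|u|=0$;*
* *(c) $u$ is a vortex.*

Thus the growth hypothesis of [MP] is unnecessary, and for solutions with a zero, stability can replace minimality. In particular, every solution with $|u|\to1$ and $|\deg_\infty u|\ge2$ is unstable. Also, Brezis' question on the symmetry of degree-one solutions [B] has a positive answer among stable solutions, with no rate of convergence assumed.

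**Theorem B.** *Let $N\in\{4,5,6\}$. Every nonconstant stable solution $u:\mathbb R^N\to\mathbb R^N$ of (1) is a vortex.*

Hence, for $3\le N\le6$, the nonconstant local minimizers are exactly the vortices. This is false for $N\ge8$ (Section 7). Theorem B rests on the following result.

**Theorem C.** *Let $n\in\{3,4,5\}$, and let $w:\mathbb S^n\to\mathbb S^n$ be a smooth nonconstant harmonic map. If $w(x/|x|)$ is a stable harmonic map on $\mathbb R^{n+1}$, then $w$ is an isometry.*

The case $n=3$ is known (Nakajima [N]; see also [LW2]). For $n=2$ the minimizing tangent maps were classified in [BCL]. To our knowledge the cases $n=4,5$ are new even for minimizing maps; see [GGZ] for the state of this classification problem.

We do not settle dimension $N=7$. Nor do we decide whether $\mathbb R^3$ carries nonconstant stable solutions without zeros.

### Method and credits

Section 2 uses Mironescu's division trick [M], as in [MP, P], and extracts from it a sharp inequality for spherical means.

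In Section 3 we test stability with fields that reduce to the translation modes when $u=U$. Liu and Zhao [LZ] use the same principle in the plane, with different fields and a different argument for the sign.

Section 4 uses the extension lemma of Hardt, Kinderlehrer and Lin [HKL].

Section 5 builds on X. Li's method [L] for excluding stable tangent maps with links $\mathbb S^n\to\mathbb S^k$, $k>n$. The fields $Y_j-K_j$, their pairing with $X_j$, and the use of spherical harmonics come from that paper.

The capacity argument in Section 6 follows Hong and Wang [HW].

## 2. A sharp bound for solutions with a zero

Let $N\ge3$ and let $u$ solve (1) with $u(0)=0$. Set
$$F=f^2,\qquad v=u/f,\qquad y=|v|^2,\qquad \sigma=1-y,\qquad \mathcal V=\tfrac{N-1}{r^2}+F\sigma .$$
Write $\operatorname{div}_F Z=F^{-1}\operatorname{div}(FZ)$ and $\Delta_F=\operatorname{div}_F\nabla$. Away from the origin,
$$\Delta_Fv=-\mathcal Vv,\qquad \tfrac12\Delta_Fy=|\nabla v|^2-\mathcal Vy. \tag{2}$$

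In polar coordinates, $v(r,\theta)=\frac r{f(r)}\int_0^1\nabla u(tr\theta)\theta\,dt$. So $v$ is bounded and smooth on $[0,\infty)\times\mathbb S^{N-1}$, and $v(0,\cdot)$ is linear.

Let $\langle\cdot\rangle$ denote the mean over $\theta$, and define
$$P(r)=\big\langle|\nabla_\theta v|^2-(N-1)|v|^2-r^2|v_r|^2+\tfrac12r^2F\sigma^2\big\rangle .$$

**Proposition 1.**

* *(i) $P$ is nondecreasing and $P(0)=0$. If $P\equiv0$, then $u$ is a vortex.*
* *(ii) $\langle\sigma\rangle\ge0$; that is, $\langle|u|^2\rangle\le f^2$ for every $r$. If $\sigma\equiv0$, then $u$ is a vortex.*

*Proof.* Since $v(0,\cdot)$ is linear, $P(0)=0$. Differentiating $P$ and using (2) gives
$$P'=\Big\langle 2r\Big(N-2+\frac{2rf'}f\Big)|v_r|^2+\tfrac12(r^2F)'\sigma^2\Big\rangle\ge0 .$$
If $P\equiv0$, then $v_r=0$ and $|v|=1$. Thus $v=v(0,\cdot)$ is a linear isometry, which proves (i).

Averaging the second identity in (2) gives
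$$-\tfrac12\Delta_F\langle\sigma\rangle+F\langle\sigma\rangle=\frac P{r^2}+\big\langle2|v_r|^2+\tfrac12F\sigma^2\big\rangle\ge0. \tag{3}$$
We have $\sigma\ge1-1/F$, and the right side tends to $0$ at infinity. So for $\varepsilon>0$ the function $\zeta=(-\langle\sigma\rangle-\varepsilon)_+$ has bounded support. Multiplying (3) by $F\zeta$ and integrating yields
$$\int \tfrac12F|\nabla\zeta|^2+F^2\zeta(\zeta+\varepsilon)\le0 .$$
Hence $\zeta=0$, and so $\langle\sigma\rangle\ge0$. If $\sigma\equiv0$, then (3) forces $P\equiv0$. ∎

## 3. Stable solutions with a zero in $\mathbb R^3$

In this section $N=3$. Put
$$h=1-\frac{rf'}f,\qquad b=\frac1r,\qquad c=\frac hr,\qquad g=fc=\frac fr-f' .$$
The profile equation and its derivative give
$$\Delta_Fb=-\frac{2(b-c)}{r^2},\qquad \frac{\Delta g}{g}=\frac6{r^2}-(1-F)-2F\,\frac{1-h}h. \tag{4}$$

**Lemma 2.** *For $r>0$ we have $0<h<1$, $|c'|\le2c/r$, and*
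$$\Theta:=\frac1{r^2}-\Big(\frac{c'}c\Big)^2+F\Big(\frac5h-\frac32\Big)-\frac32>0 .$$

*Proof.* Let $k=1-F$. Since $f'>0$, we have $h<1$. The profile equation gives
$$r^2fh=\int_0^rt^3kf\,dt,\qquad rh'=r^2k-h(3-h). \tag{5}$$
So $h>0$, and $f/r$ is decreasing. As $k$ is also decreasing, the first formula gives $r^2k\le5h$. The second then gives $rh'\le h(2+h)$.

We next show that $h'>0$. From (5),
$$(r^2Fh')'=2r^2FG,\qquad G=1-F(2-h).$$
Since $G(0)=1$, we have $h'>0$ near $0$. At a first zero $r_0$ of $h'$ we would have $G(r_0)\le0$. But $G'<0$ wherever $h'\le0$, so $G$ and $h'$ would be negative on all of $(r_0,\infty)$. This contradicts $h<1$ and $h\to1$.

Since $rc'/c=rh'/h-1$, we have proved
$$-1\le rc'/c\le1+h. \tag{6}$$

The bounded function $M=r^2k/F$ satisfies
$$M'=2r(h/F-1)\ge\tfrac{2r}5(M-5).$$
Therefore $M\le5$, that is, $F\ge r^2/(r^2+5)$. By (5), the monotonicity of $f$, and Jensen's inequality,
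$$h\le\frac1{r^2}\int_0^rt^3k\,dt\le\frac1{2r^2}\int_0^{r^2}\frac{5t}{t+5}\,dt\le\frac{5r^2}{2(r^2+10)} .$$
Hence $r^2\ge20h/(5-2h)$, and so $F\ge4h/(5+2h)$. These bounds and (6) give
$$F\Big(\frac5h-\frac32\Big)\ge\frac{20-6h}{5+2h}\ge2+(1-h),$$
$$\Big(\frac{c'}c\Big)^2-\frac1{r^2}\le\frac{h(2+h)}{r^2}\le\frac{(2+h)(5-2h)}{20}\le\frac12+\frac{1-h}{20}.$$
Thus $\Theta\ge\frac{19}{20}(1-h)>0$. ∎

**Proposition 3.** *A stable solution $u:\mathbb R^3\to\mathbb R^3$ with $u(0)=0$ is a vortex.*

*Proof.* For $a=1,2,3$ define
$$\phi_a=f\psi_a,\qquad \psi_a=b\,e_a-c\,v_av .$$
Equivalently, $\phi_a=\frac fre_a-\frac h{rf}u_au$. These fields are smooth on $\mathbb R^3$ and are $O(1/r)$ at infinity. If $u=U$, then $\phi_a=\partial_aU$.

Let $\eta_R(x)=\eta(|x|/R)$ be a radial cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$. We have the general identity
$$Q(\eta_R\phi)=\int\eta_R^2\,\phi\cdot L\phi+|\phi|^2|\nabla\eta_R|^2. \tag{7}$$
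So stability gives
$$\int\eta_R^2\sum_a\phi_a\cdot L\phi_a\ge-C/R. \tag{8}$$

Call a function *negligible* if it has the form $\Delta_FA+\operatorname{div}_FZ$, where $A=O(r^{-2})$ and $Z=O(r^{-3})$ on $\mathbb R^3\setminus\{0\}$, and $\nabla A=O(r^{-3})$ near $0$. Integration by parts shows that its integral against $F\eta_R^2$ is $O(1/R)$. There is no boundary term at the origin because $F=O(r^2)$. We write $\simeq$ for equality up to a negligible function.

*Step 1: the second variation.* We have
$$L(f\psi)=f\big(-\Delta_F\psi-\mathcal V\psi+2F(v\cdot\psi)v\big).$$
By (2),
$$\Delta_F(c\,v\otimes v)=(\Delta_Fc-2c\mathcal V)\,v\otimes v+2c'\partial_r(v\otimes v)+2c\sum_i\partial_iv\otimes\partial_iv .$$
Contract with $bI-c\,v\otimes v$, and substitute $2|\nabla v|^2=\Delta_Fy+2\mathcal Vy$. For $J=F^{-1}\sum_a\phi_a\cdot L\phi_a$ this gives
$$\begin{aligned}J={}&-(3b-cy)\Delta_Fb+(b-cy)(y\Delta_Fc+2c'y_r)+bc\,\Delta_Fy\\&-\tfrac12c^2|\nabla y|^2+\mathcal V(c^2y^2+2bcy-3b^2)+2Fy(b-cy)^2 .\end{aligned}$$
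The first line equals
$$(2cy-3b)\Delta_Fb+c'^2y^2+\Delta_F(bcy)-\operatorname{div}_F(2cy\nabla b+cy^2\nabla c),$$
and the last two terms here are negligible by Lemma 2. Therefore
$$J\simeq p(y)-\tfrac12c^2|\nabla\sigma|^2,$$
where $p(y)=p_0+p_1y+p_2y^2+p_3y^3$ has radial coefficients that do not depend on $u$. Using (4) and $\mathcal V=2r^{-2}+F-Fy$, we find
$$p_1=\frac{4c^2}{r^2}+F(2bc+5b^2),\qquad p_2=c'^2+\frac{2c^2}{r^2}+F(c^2-6bc),\qquad p_3=Fc^2 .$$

For $u=U$ we have $J=0$ and $y=1$. Hence $p(1)\simeq0$. Moreover,
$$p(y)-p(1)=-K\sigma+(p_2+2p_3+p_3y)\sigma^2,$$
where
$$K=p_1+2p_2+3p_3=2c'^2+\frac{8c^2}{r^2}+5F(b-c)^2\ge0 .$$

*Step 2: the sign.* We have
$$g^2|\nabla\sigma|^2=|\nabla(g\sigma)|^2+\sigma^2g\Delta g-\operatorname{div}(\sigma^2g\nabla g).$$
After division by $F$, the last term is negligible. Also $p_3y=c^2|u|^2\le c^2$. Finally, (4) gives
$$\tfrac12c^2\,\frac{\Delta g}g-(p_2+2p_3+c^2)=c^2\Theta .$$
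Consequently, up to a negligible function,
$$J\le-K\sigma-c^2\Theta\sigma^2 .$$
Inserting this in (8), we obtain
$$\int\eta_R^2F\big(K\sigma+c^2\Theta\sigma^2\big)\le C/R .$$

The weight $\eta_R^2FK$ is radial and nonnegative. By Proposition 1(ii), the first term therefore has nonnegative integral. Letting $R\to\infty$ and using $\Theta>0$, we get $\sigma\equiv0$. By Proposition 1(ii), $u$ is a vortex. ∎

## 4. Proof of Theorem A

Vortices are local minimizers [MP], so (c) implies (a) and (b).

**(b) implies (c).** Choose $x_k$ with $u(x_k)\to0$. A subsequence of $u(x_k+\cdot)$ converges in $C^2_{\rm loc}$ to a stable solution vanishing at $0$. By Proposition 3 this limit is a vortex. So for large $k$, the map $u/|u|$ is defined and has degree $\pm1$ on $\partial B_1(x_k)$. Hence $u$ has a zero, and Proposition 3 applies to a translate of $u$.

**(a) implies (b).** A local minimizer is stable. Suppose, for contradiction, that $\rho=|u|\ge\rho_0>0$. Write $u=\rho w$ and $D(R)=\int_{B_R}|\nabla w|^2$.

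Let $H$ be the harmonic extension of $w|_{\partial B_R}$ to $B_R$. Expansion in spherical harmonics gives
$$\int_{B_R}|\nabla H|^2\le\|w\|_{L^2(\partial B_R)}\|\nabla w\|_{L^2(\partial B_R)}\le CR\sqrt{D'(R)} .$$
By the extension lemma of [HKL, Appendix], there is $\tilde w\in H^1(B_R;\mathbb S^2)$ with the same trace and with $\int|\nabla\tilde w|^2\le C\int|\nabla H|^2$, where $C$ is an absolute constant.

Comparing $u$ with $\rho\tilde w$ gives $\rho_0^2D(R)\le\int|\nabla\tilde w|^2$. Hence $D^2\le C_1R^2D'$. If $D(R)>0$, integrating $(-1/D)'\ge1/(C_1t^2)$ over $(R,\infty)$ gives $D(R)\le C_1R$.

The modulus satisfies
$$-\Delta\log\rho=1-\rho^2-|\nabla w|^2+|\nabla\log\rho|^2 .$$
Testing with $\eta_R^2$ gives
$$\int\eta_R^2\big(1-\rho^2+\tfrac12|\nabla\log\rho|^2\big)\le\int\eta_R^2|\nabla w|^2+2|\nabla\eta_R|^2\le CR .$$
Thus $\mathcal E(u,B_R)\le CR$. By the theorem of [MP] quoted in Section 1, $u$ is a vortex. This contradicts $\rho_0>0$. ∎

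## 5. Proof of Theorem C

The notation of this section is independent of the preceding ones. Integrals and norms are taken over $\mathbb S^n$ with its uniform probability measure. Put
$$e=|\nabla w|^2,\qquad \kappa=\frac{(n-1)^2}4,\qquad \mu=\kappa-(n-2)=\frac{(n-3)^2}4 .$$
Then $-\Delta w=ew$. By separation of variables and the sharp Hardy inequality [SU], stability of $w(x/|x|)$ implies that the bilinear form
$$\mathcal B(\phi,\psi)=\int\nabla\phi:\nabla\psi+(\kappa-e)\,\phi\cdot\psi$$
is nonnegative on fields pointwise orthogonal to $w$. We write $\mathcal B(\phi)=\mathcal B(\phi,\phi)$.

### 5.1. Basic inequalities

After orthogonal changes of coordinates in the source and the target, the matrix $\big(\int x_iw_j\big)$ is diagonal with nonnegative entries. Let $\bar w=\int w$ and
$$V=\int|w-\bar w|^2=1-|\bar w|^2\in(0,1].$$
For $1\le j\le n+1$ consider the fields
$$X_j=\nabla x_j\cdot\nabla w,\qquad Y_j=e_j-w_jw,\qquad K_j=(\bar w\cdot w)e_j-w_j\bar w ,$$
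where $e_j$ is the $j$-th coordinate vector.

The field $X_j/r$ is a partial derivative of $w(x/|x|)$, and $K_j$ is an infinitesimal rotation of $w$. So both are Jacobi fields of $w(x/|x|)$, which means (see also [L])
$$\mathcal B(X_j,\psi)=\mu\int X_j\cdot\psi,\qquad \mathcal B(K_j,\psi)=\kappa\int K_j\cdot\psi .$$
As $\mu\ne\kappa$, it follows that $\mathcal B(X_i,K_j)=0$. Direct computation gives
$$|K_j|^2\le|\bar w|^2-\bar w_j^2=\int Y_j\cdot K_j$$
and, for every smooth function $\eta$,
$$\mathcal B(\eta Y_j)=\int(1-w_j^2)\big(|\nabla\eta|^2+(\kappa-e)\eta^2\big)+2\eta^2|\nabla w_j|^2. \tag{9}$$

Let $VT_j$ be the squared $L^2$ norm of the spherical harmonic component of $w_j$ of degree $1$. Let $VW_j$ be the squared norm of its part of degree at least $2$. Define
$$E_j=\frac1V\int|\nabla w_j|^2=\frac1V\int ew_j^2,\qquad D_j=\frac1V\int|X_j|^2,$$
$$b_j=\frac1{\sqrt V}\int\nabla x_j\cdot\nabla w_j=\frac1{\sqrt V}\int ex_jw_j\ge0,\qquad \delta_j=E_j-n(T_j+W_j).$$
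Write $E,W,\delta$ for the sums of $E_j,W_j,\delta_j$. The eigenvalues of $-\Delta$ are $l(l+n-1)$, so
$$T_j=\frac{n+1}{n^2}b_j^2,\qquad \delta_j\ge(n+2)W_j,\qquad \sum_j(T_j+W_j)=1,\qquad \sum_jD_j=E=n+\delta .$$

**It suffices to prove $\delta=0$.** In that case $w=\bar w+Hx$ for a matrix $H\ne0$. The identity $|w|=1$ forces $H^T\bar w=0$ and $|Hx|$ to be constant. So $H$ is invertible, $\bar w=0$, and $H$ is orthogonal.

By (9) with $\eta=1$ and the bound on $K_j$, we have $\mathcal B(Y_j-K_j)\le VA_j$, where
$$A_j=\kappa(1-T_j-W_j)-E+3E_j .$$
Also $\mathcal B(Y_j-K_j,X_j)=\mu\sqrt V\,b_j$. The Cauchy–Schwarz inequality for $\mathcal B$, together with $V\le1$, gives
$$A_j\ge0,\qquad \mu b_j^2\le A_jD_j,\qquad \sum_jA_j=n\mu-(n-2)\delta. \tag{10}$$
If $n=3$, then $\mu=0$, and so $\delta=0$.

Now let $n\in\{4,5\}$. Set
$$\lambda=3n-\kappa,\qquad \beta=\frac{\lambda(n+1)}{\mu n^2},\qquad R=n-\kappa+\delta>0,\qquad s_j=\frac{3\delta_j+\lambda W_j}R\ge0 .$$
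Then
$$A_j=\beta\mu b_j^2-R(1-s_j). \tag{11}$$
By (10), $R(1-s_j)\le A_j(\beta D_j-1)$. Taking square roots and summing, Cauchy–Schwarz gives
$$R\Big(\sum_j\sqrt{(1-s_j)_+}\Big)^2\le\beta E\sum_jA_j. \tag{12}$$
If all $s_j<1$, then all $\beta D_j>1$, and we get the sharper bound
$$R\Big(\sum_j\sqrt{1-s_j}\Big)^2\le(\beta E-n-1)\sum_jA_j. \tag{13}$$

### 5.2. The case $n=4$

Here $\beta=\frac{195}{16}$, $R=\frac74+\delta$ and $R\sum s_j\le\frac{37}8\delta$. Also $\sum A_j=1-2\delta$, so $\delta\le\frac12$.

Since $\sqrt{(1-s)_+}\ge1-s$ for $s\ge0$, the left side of (12) is at least
$$R\Big(5-\frac{37\delta}{8R}\Big)^2\ge\frac{175}4-\frac{85}4\delta .$$
The right side is at most $55(1-2\delta)$. Hence $\delta<\frac17$, and so all $s_j<1$. Now (13) gives
$$\frac{175}4-\frac{85}4\delta\le\Big(\frac{175}4+\frac{195}{16}\delta\Big)(1-2\delta)\le\frac{175}4-75\delta .$$
Therefore $\delta=0$.

### 5.3. The case $n=5$

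Here $\kappa=4$, $\mu=1$, $\lambda=11$, $\beta=\frac{66}{25}$ and $R=1+\delta$. Also $\sum A_j=5-3\delta$, so $R\le\frac83$. Suppose that $\delta>0$.

Let $VZ$ be the squared norm of the component of $w$ of degree $3$. Then $\delta\ge7W+9Z$, and hence
$$\sum_js_j\le S-\frac{99Z}{7R},\qquad S:=\frac{32\,\delta}{7R}\le\frac{20}7. \tag{14}$$
Relabel the coordinates so that $s_1=\max_js_j$. All decimals below are exact or rounded in the safe direction.

**Step 1: $s_1>\frac{80}{81}$.** Suppose not. Put $c=\frac45$ if $s_1\le\frac{15}{16}$, and $c=\frac9{10}$ otherwise. In both cases $\sqrt{1-s_j}\ge1-cs_j$ for all $j$. By (13) and (14),
$$(6-cS)^2\le\frac{(7.2+2.64\delta)(5-3\delta)}R=36-44.4\frac\delta R-7.92\frac{\delta^2}R\le36-9.7S-0.37S^2 .$$
Thus $(c^2+0.37)S\le12c-9.7$. For $c=\frac45$ the right side is negative, which is impossible. For $c=\frac9{10}$ we get $S\le\frac{110}{118}<\frac{15}{16}<s_1$, which contradicts (14).

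**Step 2: a lower bound for each $b_j$.** Put
$$z_0=\beta-\frac6{5+3\delta},\qquad b_*^2=\frac R{z_0}=\frac{25(1+\delta)(5+3\delta)}{18(10+11\delta)} .$$
We claim that
$$b_j\ge b_*(1-s_j)\quad\text{for every }j. \tag{15}$$

The stress tensor of a harmonic map is divergence free. Testing it with the vector field $x_j\nabla x_j$ gives
$$4\int ex_j^2=V(E-2D_j). \tag{16}$$
Cauchy–Schwarz with weight $e$ gives $b_j^2\le E_j\int ex_j^2$. Therefore $4b_j^2\le E_j(E-2D_j)$.

To prove (15) we may assume $s_j<1$. By (10) and (11), $b_j>0$, the number $z=R(1-s_j)/b_j^2$ is less than $\beta$, and $D_j\ge1/(\beta-z)$. Since $\delta_j\ge7W_j$, we also have $E_j\le\frac65b_j^2+\frac38Rs_j$. Hence
$$\frac E2\ge D_j+\frac{2b_j^2}{E_j}\ge\frac1{\beta-z}+\frac53-\frac{25}{48}\,\frac{zs_j}{1-s_j}.$$
As $\frac E2-\frac53=\frac1{\beta-z_0}$, this reads
$$\frac{z-z_0}{(\beta-z)(\beta-z_0)}\le\frac{25}{48}\,\frac{zs_j}{1-s_j}.$$
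If (15) fails, then $z>z_0/(1-s_j)$, so $0\le\frac{s_j}{1-s_j}<\frac{z-z_0}{z_0}$. It follows that
$$\frac{z_0}{\beta-z_0}<\frac{25}{48}z(\beta-z)\le\frac{25\beta^2}{192}<1 .$$
This is impossible, because $z_0\ge\frac{36}{25}>\frac\beta2$. So (15) holds.

The function $b_*$ increases with $\delta$. For $\delta>0$, the inequality $b_*\ge\frac56+\frac\delta5$ is equivalent to $125+90\delta-396\delta^2\ge0$, which holds for $\delta\le\frac23$. Thus
$$b_*\ge\tfrac{19}{30}+\tfrac15\min\{R,\tfrac53\}. \tag{17}$$
In particular $99b_*/(7R)\ge4$. Summing (15) over $j\ge2$ and using (14) and Step 1, we obtain
$$\sum_{j\ge2}b_j\ge b_*\Big(1.416+\frac{4.571}R\Big)+4Z. \tag{18}$$

**Step 3: an upper bound for the same sum.** Let $p=x_1^2-\frac16$. This is a spherical harmonic with eigenvalue $12$ and $\|p\|^2=\frac5{144}$. For $\tau>0$ put $\gamma=\tau^2/3$ and $\eta=1+\gamma p$. We test with
$$\phi_1=\eta Y_1-K_1,\qquad \phi_j=\eta Y_j-K_j-\tau X_j\quad(j\ge2).$$

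By (9), (16) and $\eta^2\ge1+2\gamma p$,
$$\sum_j\mathcal B(\eta Y_j)=\int5|\nabla\eta|^2+(20-3e)\eta^2\le20+\tfrac{25}9\gamma^2-3VE-\tau^2V\big(\tfrac E6-D_1\big).$$

The terms of $\sum_j\mathcal B(\phi_j)$ that involve $K_j$ contribute at most
$$20|\bar w|^2-40\,\bar w\cdot\!\int\eta w\le-20(1-V)+40\gamma\|p\|\sqrt{(1-V)VW}.$$

The terms that involve $X_j$ contribute
$$\tau^2V(E-D_1)-2\tau\sum_{j\ge2}\int\eta\,\nabla x_j\cdot\nabla w_j .$$
For $j\ge2$, integration by parts gives
$$\int p\,\nabla x_j\cdot\nabla w_j=\frac1{24}\int x_jw_j+7\int w_j\,x_j\big(x_1^2-\tfrac18\big).$$
The first integral on the right is nonnegative. The function $x_j(x_1^2-\frac18)$ is a spherical harmonic of degree $3$ with squared norm $\frac7{1920}$. Since $7\sqrt{7/384}<1$, we get
$$\sum_{j\ge2}\int p\,\nabla x_j\cdot\nabla w_j\ge-\sqrt{VZ}.$$

When we add the three contributions, $D_1$ cancels. Choose $\tau=0.9\sqrt V$ and divide by $V$. The inequality $\sum_j\mathcal B(\phi_j)\ge0$ then gives
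$$1.8\sum_{j\ge2}b_j\le5-3\delta+0.2025+0.675\,VE+0.486\sqrt Z+\sqrt{4.05(1-V)W}.$$
Now use $E=5+\delta$, $W\le\delta/7$, and
$$\sqrt{4.05(1-V)W}\le3.375(1-V)+0.3W,\qquad 0.486\sqrt Z\le7.2Z+0.0083 .$$
The result is
$$1.8\Big(\sum_{j\ge2}b_j-4Z\Big)\le8.586-2.282\,\delta. \tag{19}$$

**Step 4: contradiction.** Together, (18) and (19) give
$$b_*\Big(1.416+\frac{4.571}R\Big)+1.267R\le6.038 .$$
We bound the left side from below using (17) and the arithmetic–geometric mean inequality.

* If $R\le\frac53$, it is at least $1.81+1.55R+2.89/R>6.04$.
* If $R\ge\frac53$, it is at least $1.36+1.26R+4.41/R>6.07$.

Both are contradictions. So $\delta=0$, and Theorem C is proved. ∎

## 6. Proof of Theorem B

Let $u$ be a nonconstant stable solution, with $N\in\{4,5,6\}$.

**Step 1: energy bound.** Put $s=1-|u|^2$ and $Y_a=e_a-u_au$. Then
$$LY_a=2\nabla u_a\cdot\nabla u-sY_a,\qquad \sum_a|Y_a|^2=N-1+s^2 .$$
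Identity (7) holds for any $\eta\in C_c^\infty$. Summing it over the fields $Y_a$ gives
$$\int\eta^2\big((N-1)s+\tfrac12|\nabla s|^2-2|\nabla u|^2\big)\le N\int|\nabla\eta|^2 .$$
Equation (1) gives $s=|\nabla u|^2+s^2+\frac12\Delta s$. Substitute this, integrate $\Delta s$ by parts, and absorb the resulting term using $\frac12|\nabla s|^2$. We obtain
$$\int\eta^2\big((N-3)|\nabla u|^2+(N-1)s^2\big)\le C\int|\nabla\eta|^2. \tag{20}$$

Thus $R^{2-N}\mathcal E(u,B_R)$ is bounded. It has a positive limit as $R\to\infty$, by the standard monotonicity formula
$$\frac d{dR}\big(R^{2-N}\mathcal E(u,B_R)\big)\ge R^{2-N}\int_{\partial B_R}|\partial_ru|^2. \tag{21}$$

**Step 2: blow-down.** Let $R_k\to\infty$ and $u_k(x)=u(R_kx)$. Along a subsequence, $u_k\rightharpoonup u_\infty$ in $H^1_{\rm loc}$ with $|u_\infty|=1$, and
$$\big(\tfrac12|\nabla u_k|^2+\tfrac14R_k^2(1-|u_k|^2)^2\big)dx\rightharpoonup\nu$$
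for a Radon measure $\nu$.

We use the following standard consequence of small-energy regularity ([CS, LW1]; see also [MP, §4]). For some $\varepsilon_0>0$, the set
$$\Sigma=\{x:\nu(B_r(x))\ge\varepsilon_0r^{N-2}\text{ for all }r>0\}$$
is closed and has locally finite $\mathcal H^{N-2}$ measure. Locally outside $\Sigma$, the map $u_\infty$ is smooth, $u_k\to u_\infty$ in $C^1$, and $1-|u_k|^2=O(R_k^{-2})$.

Compact sets of finite $\mathcal H^{N-2}$ measure have zero $H^1$-capacity. By (20), $\int\eta^2d\nu\le C\int|\nabla\eta|^2$, so $\nu(\Sigma)=0$. Hence $\nu=\frac12|\nabla u_\infty|^2dx$. It follows that $u_k\to u_\infty$ strongly in $H^1_{\rm loc}$ and that the potential term tends to $0$ in $L^1_{\rm loc}$.

We can therefore pass to the limit in $\operatorname{div}(u_k\wedge\nabla u_k)=0$ and in the stress tensor identity. So $u_\infty$ is a stationary harmonic map into $\mathbb S^{N-1}$. By (21), it is nonconstant and $0$-homogeneous.

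**Step 3: the limit is stable.** Let $X$ be smooth, orthogonal to $u_\infty$, and compactly supported outside $\Sigma$. The fields
$$\phi_k=(u_\infty\cdot u_k)X-(X\cdot u_k)u_\infty$$
are orthogonal to $u_k$ and converge to $X$ in $C^1$. Stability of $u$ gives
$$\int|\nabla\phi_k|^2\ge\int R_k^2(1-|u_k|^2)|u_k|^2|\phi_k|^2 .$$
The nonnegative densities
$$R_k^2(1-|u_k|^2)|u_k|^2=|\nabla u_k|^2-\tfrac12\Delta|u_k|^2$$
converge to $|\nabla u_\infty|^2$ as distributions, and hence as measures. Thus
$$\int|\nabla X|^2\ge\int|\nabla u_\infty|^2|X|^2 .$$
Since $\Sigma$ has zero capacity, approximation extends this to all compactly supported $X\in H^1\cap L^\infty$ orthogonal to $u_\infty$.

**Step 4: conclusion.** Lin and Wang [LW2] proved that, for $m\in\{3,4,5\}$, the singular set of a stable stationary harmonic map from an $N$-dimensional domain into $\mathbb S^m$ has Hausdorff dimension at most $N-m-1$ (see also [L, Theorem 1.1]). Here $m=N-1$, and the singular set of $u_\infty$ is a cone. So $u_\infty$ is smooth away from $0$.

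By Theorem C, $u_\infty=Tx/|x|$ for some $T\in O(N)$. Consequently $\Sigma\subset\{0\}$, and $u_k\to u_\infty$ in $C^1$ near the unit sphere. By degree theory, $u$ has a zero.

Translate this zero to the origin, and apply the preceding argument to the translated solution. Near the unit sphere we then have
$$u_k\to T'x/|x|\ \text{ in }C^1,\qquad 1-|u_k|^2=O(R_k^{-2}),$$
for some $T'\in O(N)$. Since $1-f=O(r^{-2})$ and $rf'\to0$, the function $P$ of Section 2 satisfies
$$P(R_k)\to\big\langle|\nabla_\theta(T'\theta)|^2\big\rangle-(N-1)=0 .$$
By Proposition 1(i), $P\equiv0$ and $u$ is a vortex. ∎

## 7. Failure for $N\ge8$

We recall a known mechanism (compare [INSZ, IR]). Let $N\ge8$, let $U_7$ be the equivariant solution in $\mathbb R^7$ with profile $f$, and put
$$u(x)=(U_7(x_1,\dots,x_7),0)\in\mathbb R^N .$$
On $\mathbb R^7\setminus\{0\}$ the positive function $\xi=fr^{-5/2}$ satisfies
$$\Delta\xi+(1-f^2)\xi=-\Big(\frac14+\frac{5rf'}f\Big)\frac\xi{r^2}<0 .$$
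So the operator $-\Delta-(1-f^2)$ is nonnegative on $\mathbb R^7$. Applying this on slices, we get for every compactly supported $\phi$
$$\mathcal E(u+\phi)-\mathcal E(u)\ge\tfrac12\int|\nabla\phi|^2-(1-|u|^2)|\phi|^2\ge0 .$$
Thus $u$ is a nonconstant local minimizer. It vanishes on a line, so it is not a vortex.

For local minimizers $\mathbb R^N\to\mathbb R^N$, the only undecided dimension is therefore $N=7$.
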